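\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\Lie}{\mathcal L}
\newcommand{\tM}{\widetilde M}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fk}{\mathfrak k}
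\newcommand{\fv}{\mathfrak v}
\newcommand{\ft}{\mathfrak t}
\title[Hermitian manifolds with nonpositive bisectional curvature]
{Chern holonomy and compact Hermitian manifolds\\
with nonpositive bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the structure of compact Hermitian manifolds with
nonpositive Chern bisectional curvature, with no K\"ahler assumption
on the metric or on the manifold. This is the Hermitian case of a
splitting conjecture of Yau, proved for K\"ahler metrics by Wu--Zheng
and Liu. The generic kernel of the first Chern--Ricci form is the
trivial factor of the restricted Chern holonomy. On the universal
cover it is generated by a proper isometric action of a complex Lie
group. The closures of its leaves are locally homogeneous, and they
are the fibers of a holomorphic map onto a canonically polarized
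orbifold. The leaves are compact in dimension at most three, but they
can be dense in dimension four. The proof finds Killing fields at
positive times of the second Chern--Ricci flow, and relates them to
the given metric by Liao's holonomy-preservation method.
\end{abstract}
\maketitle

\section{Introduction}
Let \((M,g)\) be a compact Hermitian manifold of complex dimension
\(n\), and let \(R\) be the curvature of its Chern connection. The
bisectional curvature is \emph{nonpositive} if
\begin{equation}\label{eq:nonpos}
 \langle R(u,\bar u)x,x\rangle\le0
 \qquad\text{for all }u,x\in T^{1,0}M .
\end{equation}
Equivalently, the tangent bundle is Griffiths seminegative.
Chern-flat manifolds and compact quotients of bounded symmetric
domains satisfy \eqref{eq:nonpos}, and the condition passes to
products and complex submanifolds. It makes the first Chern--Ricci
form \(\Ric^{(1)}=\tr R\) nonpositive. The maximal rank \(r\) of this
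form is the \emph{Ricci rank} of \(g\).

For K\"ahler metrics, Yau conjectured that a finite cover of \(M\)
is a holomorphic and metric bundle of flat tori over a manifold with
nonpositive bisectional curvature and negative first Chern class
\cite{Yau}. Wu and Zheng proved this for real-analytic metrics
\cite{WZ}. Liu proved it in general, using the K\"ahler--Ricci flow
\cite{Liu}.

For Hermitian metrics, Lee adapted Liu's estimate to the second
Chern--Ricci flow
\begin{equation}\label{eq:flow}
 \partial_tg_{i\bar j}=-g^{k\bar l}R_{k\bar l i\bar j},
\end{equation}
and showed that \(K_M\) is ample when \(r=n\) \cite{Lee1}.
His splitting theorem in the degenerate case assumes that the metric
is K\"ahler \cite[Corollary 7.1]{Lee2}. To our knowledge, the
structure of \(M\) has remained open when \(0<r<n\) and \(M\) is not
K\"ahler. Torsion causes two difficulties. The Ricci kernel is a
condition on the form indices of \(R\), whereas holonomy acts on its
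endomorphism indices, and no symmetry exchanges the two. There is
also no de Rham theorem to convert a parallel splitting into a
product.

We settle this case. The answer differs from the K\"ahler one in
three ways. Tori are replaced by quotients of complex Lie groups,
the horizontal distribution need not be integrable, and the leaves
of the Ricci kernel need not be closed.

\subsection{A holonomy splitting theorem}
Write \(\tM\) for the universal cover and \(\Pi\) for its deck group.
Let \(\cN\subset T^{1,0}M\) be the subbundle fixed by the restricted
Chern holonomy. On \(\tM\) it is spanned by the parallel vector
fields.

\begin{theorem}\label{thm:split}
Let \((M,g)\) be a compact Hermitian manifold with nonpositive
bisectional curvature and Ricci rank \(r\).
\begin{enumerate}
\item The bundle \(\cN\) has rank \(n-r\) and is contained in the
kernel of \(\Ric^{(1)}\).
\item A connected complex Lie group \(L\) of dimension \(n-r\),
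normalized by \(\Pi\), acts on \(\tM\) holomorphically,
isometrically and properly. Its stabilizers are finite and its
orbits are the leaves of \(\cN\).
\item The orbifold \(Y=\tM/L\) has a Hermitian metric \(g_Y\) of
nonpositive bisectional curvature. As a Hermitian holomorphic bundle,
\(T^{1,0}\tM\) is the orthogonal sum of the flat bundle \(\cN\) and
the pullback of \((T^{1,0}Y,g_Y)\).
\end{enumerate}
\end{theorem}

Conversely, a metric with the splitting in (3) satisfies
\eqref{eq:nonpos}.

\subsection{The fibration theorem}
The group \(\Pi\) need not act discretely on \(Y\). The next theorem
shows that a symmetric factor accounts for all of this failure.

\begin{theorem}\label{thm:fibration}
In Theorem~\ref{thm:split}, \(Y\) is a holomorphic and isometric
product \(\Omega\times Y'\). Here \(\Omega\) is a bounded symmetric
domain, possibly a point, with a symmetric metric. The group \(\Pi\)
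preserves both factors and acts on \(Y'\) through a discrete group.
\begin{enumerate}
\item The quotient \(Z=Y'/\Pi\) is a projective orbifold with ample
orbifold canonical bundle and nonpositive bisectional curvature.
\item The fibers of the orbifold submersion \(M\to Z\) are the
closures of the leaves of \(\cN\). They are locally homogeneous, and
their universal covers are biholomorphic to
\(\Omega\times\widetilde L\).
\item If \(L\) is solvable, or if \(n\le3\), then \(\Omega\) is a
point and the fibers are compact Chern-flat manifolds.
\end{enumerate}
\end{theorem}

\subsection{Prior work and scope}
The method comes from Liao's theorem that \eqref{eq:flow} preserves
Chern holonomy, including at the initial time \cite{Liao}. His proof
places all time derivatives at one positive time in a fixed linear
space, and then continues analytically in time. We use this in both
directions. The continuation argument carries Killing fields from
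positive time back to \(g\). The preservation theorem carries parallel
fields forward, to a time at which the Ricci form has constant rank.
Together they identify the Ricci kernel with \(\cN\).

Lemma~\ref{lem:pinch} is a version of the estimate of Liu and Lee.
We reprove it because we need to know which connection appears in it.
That connection is Ustinovskiy's torsion-twisted connection. For
nonnegative curvature, he used it to obtain a Lie group action after
a small deformation of the metric \cite{Ust}. Our
Proposition~\ref{prop:killing} is modeled on that result, and
Corollary~\ref{cor:positive} removes the deformation from it.

Nadel \cite{Nadel} and Frankel \cite{Frankel} showed that the
universal cover of a canonically polarized manifold is the product of
a symmetric domain and a factor with discrete automorphism group.
Claudon and Touzet studied the analogue for transversely K\"ahler
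foliations \cite{CT}. Section~\ref{sec:fibration} proves the version
needed here directly from \eqref{eq:nonpos}. Its first step follows
Nadel's idea of taking the determinant of an abelian ideal.
For recent work on nefness and ampleness of \(K_M\) under sign
conditions on Hermitian holomorphic sectional curvature, see
\cite{Tang,QT}. We do not use those results.

Section~\ref{sec:examples} gives two examples.
Section~\ref{sec:flow} constructs the Killing fields,
Section~\ref{sec:holonomy} proves the holonomy splitting, and
Section~\ref{sec:fibration} completes both theorems.
Section~\ref{sec:further} treats the opposite sign and compares with
the K\"ahler case. Coordinate calculations are in
Appendix~\ref{app}.

\subsection*{Conventions}
Manifolds are connected. In holomorphic coordinates
\(\nabla_i\partial_k=\Gamma_{ik}^p\partial_p\), with
\[
 \Gamma_{ik}^p=g^{p\bar q}\partial_ig_{k\bar q},\qquad
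 R_{i\bar jk}{}^p=-\partial_{\bar j}\Gamma_{ik}^p,\qquad
 T_{ik}^p=\Gamma_{ik}^p-\Gamma_{ki}^p .
\]
We regard \(R_{i\bar j}\) as an endomorphism and put
\[
 \sigma_{i\bar j}=-\tr R_{i\bar j}=\partial_i\partial_{\bar j}\log\det g,
 \qquad S=g^{k\bar l}R_{k\bar l}.
\]
Hermitian forms are identified with real \((1,1)\)-forms.
A \emph{complex Killing field} is a holomorphic vector field \(\xi\)
with \(\Lie_\xi g=0\), so that its real and imaginary parts are both
Killing. We abbreviate plurisubharmonic to psh.

\section{Two explicit examples}\label{sec:examples}
\subsection{A nonintegrable horizontal distribution}
Let \(E=\C/\mathbb Z[i]\), and let \(I\to E^2\) be the Iwasawa
manifold, with holomorphic form \(\theta=dz_3-z_1dz_2\). Choose a
curve \(C\) of genus at least two with a nonconstant map to \(E\), and
give \(B=C\times C\) the product hyperbolic metric. Put
\[
 M=B\times_{E^2}I,\qquad g=g_B+|\theta|^2 .
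\]
The tangent bundle is the orthogonal holomorphic sum of a flat line
bundle and \(\ker\theta\), which is the pullback of \(T^{1,0}B\).
Hence \eqref{eq:nonpos} holds, with \(Z=B\). Since
\(\theta\wedge d\theta\not\equiv0\), the complement
\(\cN^\perp=\ker\theta\) is not integrable. No finite cover of \(M\)
is K\"ahler, because \(\theta\) is not closed.

\subsection{Dense leaves}
Take a cubic number field with one real place, and a quaternion
division algebra over it that splits at this place. The norm-one
units of an order contain a torsion-free irreducible cocompact
lattice \(\Pi\subset SL_2(\mathbb R)\times SL_2(\C)\). With
\(\mathbb H\) the upper half-plane, put
\[
 M=\Pi\backslash\bigl(\mathbb H\times SL_2(\C)\bigr).
\]
A left-invariant Hermitian metric on \(SL_2(\C)\) is Chern-flat, so
its product with the Poincar\'e metric satisfies \eqref{eq:nonpos}.
The projection of \(\Pi\) to \(SL_2(\mathbb R)\) is dense. Therefore
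the leaves of the Ricci kernel are dense in \(M\) and in every finite
cover. Here \(L=SL_2(\C)\), \(\Omega=\mathbb H\), and \(Z\) is a
point. Thus Yau's statement does not extend literally, and the
dimension bound in Theorem~\ref{thm:fibration}(3) is sharp.

\section{The Ricci kernel under the second Chern--Ricci flow}
\label{sec:flow}
Assume from now on that \(g\) satisfies \eqref{eq:nonpos}. Let
\(g(t)\), \(0\le t\le t_0\), be the smooth solution of
\eqref{eq:flow} with \(g(0)=g\); see \cite{ST}. We use two results
of Liao.

\begin{theorem}[{\cite[Section 3.2 and Corollary 3.5]{Liao}}]
\label{thm:liao}
For a smooth solution of \eqref{eq:flow} on a compact manifold:
\begin{enumerate}
\item \(g(t)\) is real-analytic in \(t\in(0,t_0)\), with values in
every spatial \(C^m\) space;
\item the space of Chern-parallel \((1,0)\)-vector fields on \(\tM\)
is independent of \(t\in[0,t_0]\).
\end{enumerate}
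\end{theorem}

\subsection{The torsion-twisted connection}
Define a connection on \(T^{1,0}M\) by
\(D_XY=\nabla_XY-T(X,Y)\) for \(X\) of type \((1,0)\), and
\(D^{0,1}=\bar\partial\). For holomorphic fields \(\xi,\eta\) and
\((1,0)\)-vectors \(X,Y,W\), we have
\begin{gather}
 D_\eta\xi=\nabla_\xi\eta-[\xi,\eta],\qquad
 (\Lie_\xi g)(X,\bar Y)=g(D_X\xi,\bar Y),\qquad
 \bar Y(\tr D\xi)=\sigma(\xi,\bar Y),\label{eq:first}\\
 R^D(X,\bar Y)\xi=R(\xi,\bar Y)X,\qquad
 R^D(X,Y)\xi=(\nabla_\xi T)(X,Y),\label{eq:curvD}\\
 (\nabla_{\bar Y}T)(X,W)=R(W,\bar Y)X-R(X,\bar Y)W.\label{eq:bianchi}
\end{gather}
Thus the complex Killing fields are exactly the \(D\)-parallel
fields. The function \(\tr D\xi\) is the divergence of \(\xi\) for
the volume form of the metric.

On endomorphism-valued \((1,1)\)-forms, let \(D\) act on the form
indices and let \(\nabla\) act on the endomorphism. Denote the
combined connection again by \(D\), and put
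\[
 \Box\beta_{i\bar j}=\partial_t\beta_{i\bar j}
 -g^{k\bar l}D_{\bar l}D_k\beta_{i\bar j}
 +g^{k\bar l}R_{i\bar lk}{}^p\beta_{p\bar j}.
\]
The same formula defines \(\Box\) on scalar forms. Along the flow,
\begin{equation}\label{eq:evol}
 \Box R=Q,\qquad \Box\sigma=-\tr Q,\qquad
 Q_{i\bar j}=g^{k\bar q}R_{i\bar jk}{}^pR_{p\bar q}
 +[S,R_{i\bar j}]+g^{k\bar l}[R_{i\bar l},R_{k\bar j}].
\end{equation}
Equations \eqref{eq:first}--\eqref{eq:evol} are verified in
Appendix~\ref{app}.

\subsection{A pinching lemma}
The flow need not preserve \eqref{eq:nonpos}. For a short time,
however, \(\sigma\) continues to control the whole curvature.
Constants in this subsection depend only on the solution on
\([0,t_0]\).

\begin{lemma}\label{lem:pinch}
There are \(t_1>0\) and \(C\) such that, on \([0,t_1]\), we have
\(\sigma\ge0\) and
\[
 |R(u,\bar v)|^2\le C\sigma(u,\bar u)\sigma(v,\bar v),\qquad
 |Q(u,\bar u)|\le C\sigma(u,\bar u).
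\]
\end{lemma}
\begin{proof}
Suppose that, at some point and time, a Hermitian form
\(s\le\sigma+g(0)\) satisfies
\begin{equation}\label{eq:pinch}
 |\langle R(u,\bar u)x,x\rangle|\le2s(u,\bar u)|x|^2
 \quad\text{for all }u,x.
\end{equation}
For unit \(x\), both forms
\(2s\pm\langle R(\cdot,\bar\cdot)x,x\rangle\) are nonnegative. Hence
\(|\langle R(u,\bar v)x,x\rangle|^2\le4s(u,\bar u)s(v,\bar v)\).
Polarizing in \(x\) and using \eqref{eq:evol}, we obtain in operator
norm
\begin{equation}\label{eq:Qbound}
 |R(u,\bar v)|^2\le C_1s(u,\bar u)s(v,\bar v),\qquad
 |Q(u,\bar u)|\le C_1s(u,\bar u).
\end{equation}
It therefore suffices to prove \eqref{eq:pinch} for \(s=\sigma\).

Put \(a=(2n+1)C_1\), \(t_1=\min(t_0,1/a)\), and \(c=1+at\).
Choose \(b>0\) so that
\(\Re\bigl(b\,g(0)+\Box g(0)\bigr)(u,\bar u)>0\) for \(u\ne0\).
For \(0<\varepsilon\le e^{-bt_0}\), set
\[
 s=\sigma+\varepsilon e^{bt}g(0),\qquad P^\pm=c\,s\,\Id\pm R .
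\]
At \(t=0\), the endomorphism \(-R(u,\bar u)\) is nonnegative with
trace \(\sigma(u,\bar u)\). So \(P^\pm(u,\bar u)\) is positive
definite for \(u\ne0\).

Suppose that positivity first fails at a time \(t\le t_1\). Then
\(\langle P(u,\bar u)x,x\rangle=0\) for \(P=P^+\) or \(P^-\) and some
unit vectors \(u,x\). At this time \eqref{eq:pinch} holds, since
\(c\le2\). The first variations in \(x\) and \(u\) give
\[
 P(u,\bar u)x=0,\qquad
 \langle P(w,\bar u)x,x\rangle=\langle P(u,\bar w)x,x\rangle=0
 \quad\text{for all }w.
\]
Extend \(u,x\) locally, independently of time, so that \(Du=0\) and
\(\nabla x=0\) at the given point and time. Differentiate
\(\langle P(u,\bar u)x,x\rangle\). The displayed identities remove
the terms containing second derivatives of \(u\) or \(x\), and the
term containing \(\partial_tg\). They also remove the zeroth-order
term of \(\Box\). Hence
\[
 \Re\langle(\Box P)(u,\bar u)x,x\rangle
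 =(\partial_t-g^{k\bar l}\partial_k\partial_{\bar l})
   \langle P(u,\bar u)x,x\rangle\le0 .
\]
On the other hand, \eqref{eq:evol} gives
\[
 \Box P=a\,s\,\Id-c(\tr Q)\Id\pm Q
   +c\varepsilon e^{bt}\bigl(b\,g(0)+\Box g(0)\bigr)\Id .
\]
By \eqref{eq:Qbound}, the same real part is strictly greater than
\((a-2nC_1-C_1)s(u,\bar u)=0\). This contradiction proves positivity
on \([0,t_1]\). Let \(\varepsilon\to0\).
\end{proof}

\subsection{Killing fields at positive time}
We use Bony's maximum principle in the following form
\cite[Section 2]{BS}. Let \(X_j\) be smooth vector fields, and let
\(f\ge0\) be a smooth function satisfying
\(\sum X_j^2f\le C(|df|+f)\) locally. Then the zero set of \(f\) is
invariant along smooth paths whose velocities are smooth combinations
of the \(X_j\).

\begin{lemma}\label{lem:positive-time}
Fix \(\tau\in(0,t_1)\). Then \(\cK=\ker\sigma(\tau)\) is a
holomorphic foliation. Evaluation at any point of \(\tM\) maps the
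complex Killing fields of \(g(\tau)\) isomorphically onto \(\cK\).
\end{lemma}
\begin{proof}
Consider \(f(u,t)=\sigma(t)(u,\bar u)\) on
\(T^{1,0}M\times(0,t_1)\). Let \(X_j\) be the \(D(t)\)-horizontal
lifts of a local real \(g(t)\)-orthonormal frame. Up to first
derivatives of \(f\), the sum \(\sum X_j^2f\) is a fixed positive
multiple of \(\Re\,g^{k\bar l}(D_{\bar l}D_k\sigma)(u,\bar u)\).
The zeroth-order term in \(\Box\sigma\) is a vertical derivative of
\(f\), and \(|\tr Q(u,\bar u)|\le Cf\). So Bony's principle applies,
and \(\cK\) is invariant under \(D(\tau)\)-parallel transport.
It is holomorphic because \(D^{0,1}=\bar\partial\), and integrable
because \(\sigma\) is closed.

We now work with \(g(\tau)\). Lemma~\ref{lem:pinch} gives
\begin{equation}\label{eq:null}
 R(\xi,\bar v)=R(v,\bar\xi)=0
 \qquad(\xi\in\cK,\ v\in T^{1,0}M).
\end{equation}
Thus \(\nabla\) is flat along each leaf. It preserves \(\cK\) there,
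by the first identity in \eqref{eq:first}. On the universal cover
\(F\) of a leaf, choose a parallel frame of the pullback of
\(T^{1,0}M\) whose first members span \(T^{1,0}F\).

Constant combinations of these first members are holomorphic fields
of constant length on the complete manifold \(F\). Their integral
curves are therefore entire, and they pass through every point in
every direction. The components of \(T\) in the frame are bounded.
They are holomorphic on \(F\), by \eqref{eq:bianchi} and
\eqref{eq:null}. Liouville's theorem now gives \(\nabla_\xi T=0\) for
\(\xi\in\cK\).

By \eqref{eq:curvD} and \eqref{eq:null}, the connection \(D\) is flat
on \(\cK\). Hence \(\cK\) has a \(D\)-parallel frame on \(\tM\).
Conversely, every \(D\)-parallel field lies in \(\cK\), by the last
identity in \eqref{eq:first}.
\end{proof}

\subsection{Returning to the initial time}
\begin{proposition}\label{prop:killing}
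The foliation \(\cK\) and the Lie algebra \(\fl\) of complex Killing
fields of \((\tM,g(\tau))\) are independent of \(\tau\in(0,t_1)\).
Every element of \(\fl\) is a complex Killing field of \(g\).
Moreover \(\cK\subset\ker\sigma(0)\) and \(\dim\fl=n-r\).
\end{proposition}
\begin{proof}
Let \(\xi\) be a complex Killing field of \(g(\tau)\). By
\eqref{eq:flow}, each \(\partial_t^jg(\tau)\) is obtained from
\(g(\tau)\) by a differential operator that commutes with local
biholomorphisms. It therefore lies in the kernel of \(\Lie_\xi\).
By Theorem~\ref{thm:liao}(1), \(\Lie_\xi g(t)\) is analytic in \(t\)
at each point, and all its derivatives vanish at \(\tau\). So it
vanishes on \((0,t_1)\), and at \(t=0\) by continuity. Since \(\tau\)
was arbitrary, this proves the first two assertions.

Equation \eqref{eq:first} gives \(\cK\subset\ker\sigma(0)\). At a
minimum of \(\log(\det g(0)/\det g(\tau))\) on \(M\), we have
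\(\sigma(0)\ge\sigma(\tau)\). At that point the two kernels agree,
which gives \(\dim\fl=n-r\).
\end{proof}

The fields in \(\fl\) are complete. They generate a connected complex
Lie group \(L\) of holomorphic isometries of every \((\tM,g(t))\),
\(0\le t<t_1\), and \(\Pi\) normalizes \(L\). Put \(k=n-r\), and fix
\(\tau\in(0,t_1)\).

\section{The holonomy splitting}\label{sec:holonomy}
We now prove that \(\cK=\cN\). Norms and curvature refer to
\(g=g(0)\) unless stated otherwise.

\subsection{Holomorphic tensors}
\begin{lemma}\label{lem:flat}
Let \(s\not\equiv0\) be a holomorphic section of
\((T^{1,0}\tM)^{\otimes m}\), with \(m\ge1\). Then \(\log|s|^2\) is
psh. If it is pluriharmonic, then \(s\) takes values in
\(\cN^{\otimes m}\).
\end{lemma}
\begin{proof}
Away from the zeros of \(s\),
\[
 \partial\bar\partial\log|s|^2(u,\bar u)
 =\frac{|(\nabla_us)^\perp|^2-\langle R(u,\bar u)s,s\rangle}{|s|^2},
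\]
where \(\perp\) denotes the component orthogonal to \(s\). The action
of \(R(u,\bar u)\) is a sum of \(m\) nonpositive operators, one for
each slot. This proves the first assertion.

In the pluriharmonic case \(s\) has no zeros, the line \(\C s\) is
parallel, and each of the \(m\) operators kills \(s\). Fix a slot, and
contract \(s\) with arbitrary covectors in all the other slots. The
resulting vectors span a parallel subbundle on which the curvature
vanishes. This subbundle lies in \(\cN\).
\end{proof}

\subsection{An integral identity}
The form \(\sigma(\tau)\) is closed with kernel \(\cK\). It descends
to a K\"ahler form on each local leaf space. Write \(\dv_\tau\) and
\(\Delta_\tau\) for the corresponding divergence and Laplacian.
Choose a basis \(\xi_1,\dots,\xi_k\) of \(\fl\), and put
\[
 \phi=\log|\xi_1\wedge\dots\wedge\xi_k|^2 .
\]
Elements of \(L\) and \(\Pi\) change \(\phi\) by additive constants,
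so \(d\phi\) is invariant under both groups.

\begin{lemma}\label{lem:integral}
The function \(\phi\) is constant. If \(\psi\not\equiv-\infty\) is an
\(L\)-invariant psh function on \(\tM\) and \(d\psi\) is
\(\Pi\)-invariant, then \(\psi\) is pluriharmonic.
\end{lemma}
\begin{proof}
Let \(\omega\) be the fundamental form of \(g\). Then
\(dV=\sigma(\tau)^r\wedge\omega^k\) is a volume form on \(M\). It
depends on \(\omega^k\) only through its value on
\((\xi_1,\bar\xi_1,\dots,\xi_k,\bar\xi_k)\), which is a constant
multiple of \(e^\phi\). An \(L\)-invariant real vector field \(w\)
commutes with the \(\xi_a\) and projects to a field \(\underline w\)
on local leaf spaces. Hence
\begin{equation}\label{eq:div}
 \Lie_w\,dV=\bigl(\dv_\tau\underline w+w(\phi)\bigr)\,dV .
\end{equation}
If \(w\) is also \(\Pi\)-invariant, the right side has integral zero
over \(M\).

First let \(w\) be the leafwise \(g\)-gradient of \(\phi\). Then
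\(\underline w=0\), so \(\int|w|^2dV=0\) and \(\phi\) is
\(L\)-invariant. Next let \(w\) be the field orthogonal to \(\cK\)
that projects to the \(\sigma(\tau)\)-gradient of \(\phi\). This gives
\[
 \int_M\bigl(\Delta_\tau\phi+|d\phi|_{\sigma(\tau)}^2\bigr)\,dV=0 .
\]
By Lemma~\ref{lem:flat}, \(\phi\) is psh, so both terms are
nonnegative. Thus \(\phi\) is constant.

Finally, define \(w\) in the same way from \(\psi\). Its coefficients
are locally integrable, and \eqref{eq:div} holds for distributions by
smoothing \(\psi\) on local leaf spaces. The nonnegative measure
\((\Delta_\tau\psi)\,dV\) therefore has total mass zero. A positive
\((1,1)\)-current with zero trace vanishes.
\end{proof}

\subsection{Identification of the flat factor}
\begin{proposition}\label{prop:equal}
We have \(\cK=\cN\). The orthogonal complement \(\cH\) of \(\cN\) is
holomorphic and \(L\)-invariant. For \(0\le t<t_1\),
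\[
 g(t)=g|_\cN\oplus g_\cH(t),
\]
where \(g_\cH(t)\) descends to local leaf spaces and has first
Chern--Ricci form \(-\sigma(t)\). The metric \(g_\cH(0)\) has
nonpositive bisectional curvature.
\end{proposition}
\begin{proof}
Lemmas~\ref{lem:flat} and \ref{lem:integral}, applied to
\(\xi_1\wedge\dots\wedge\xi_k\), give \(\cK\subset\cN\). They also
show that \(\cK\) is parallel, so it is spanned by parallel fields.
By Theorem~\ref{thm:liao}(2), the parallel fields of \(g\) are
parallel for \(g(\tau)\).

If \(\cK\ne\cN\), there is consequently a nonzero
\(g(\tau)\)-parallel field \(e\) that is \(g(\tau)\)-orthogonal to
\(\cK\). It is holomorphic of constant length, so it has an entire
integral curve \(\gamma\colon\C\to\tM\). Compactness of \(M\) gives
\(\sigma(\tau)(e,\bar e)\ge\delta>0\). For the metric \(g(\tau)\),
the function \(h=\tr De=\tr T(e,\cdot)\) is bounded. By
\eqref{eq:first},
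\[
 \partial_{\bar z}(h\circ\gamma)=\sigma(\tau)(e,\bar e)\ge\delta .
\]
Stokes' theorem on a disc of radius \(\rho\) then gives
\(\delta\rho^2\le C\rho\), which is false for large \(\rho\).
Hence \(\cK=\cN\).

The bundle \(\cH\) is parallel, hence holomorphic, and the isometries
in \(L\) preserve it. The curvature of \(g(t)\) kills its parallel
fields, so \(S(t)\) vanishes on \(\cN\). By \eqref{eq:flow},
\(g(t)(\xi,\bar Y)\) is independent of \(t\) for \(\xi\in\cN\).
This proves the decomposition. By \(L\)-invariance,
\((\cH,g_\cH(t))\) is locally the pullback of the tangent bundle of
the leaf space, with a Hermitian metric. Since the other summand is
flat, the curvature assertions follow.
\end{proof}

This proves Theorem~\ref{thm:split}, apart from properness of the
action.

\section{Leaf closures and the canonical fibration}
\label{sec:fibration}
Let \(G\) be the closure of \(\Pi L\) in the isometry group of
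\((\tM,g)\). It is a Lie group acting properly and holomorphically.
It preserves every \(g(t)\), \(0\le t<t_1\), and it normalizes
\(\fl\). Its Lie algebra \(\mathfrak g\) therefore projects to a real
Lie algebra \(\fs\) of Killing fields on local leaf spaces. Taking
\((1,0)\)-parts, we regard the elements of \(\fs\) as
\(L\)-invariant holomorphic sections of \(\cH\) on \(\tM\). The group
\(G\) acts on \(\fs\) by automorphisms, and \(L\) acts trivially.

\subsection{Semisimplicity and properness}
\begin{lemma}\label{lem:semisimple}
The Lie algebra \(\fs\) is semisimple or zero.
\end{lemma}
\begin{proof}
Otherwise, let \(\mathfrak a\) be the last nonzero term in the
derived series of its radical. It is abelian and \(\Pi\)-invariant.
Choose a real basis \(\eta_1,\dots,\eta_m\). We claim that these
sections are linearly independent over \(\C\) at some point.

Choose a point \(y\) of a local leaf space at which the
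\(\mathfrak a\)-orbit has maximal dimension. Near \(y\) the orbits
form a foliation. Suppose that \(\eta\in\mathfrak a\) vanishes at
\(y\). Its linearization takes values in the tangent space of the
orbit, and it kills that space because \(\mathfrak a\) is abelian.
It is also skew-adjoint, so it is zero. Hence \(\eta=0\) near \(y\),
and everywhere by holomorphicity. Thus the \(\eta_a(y)\) are
independent over \(\mathbb R\).

For \(\eta\in\mathfrak a\), let \(h_\eta\) be its divergence for
\(g_\cH(\tau)\). It is purely imaginary, because \(\eta+\bar\eta\) is
Killing. It is invariant under \(\zeta+\bar\zeta\) for every
\(\zeta\in\mathfrak a\). By \eqref{eq:first},
\[
 0=\bar\zeta h_\eta+\zeta h_\eta
  =\sigma(\tau)(\eta,\bar\zeta)-\overline{\sigma(\tau)(\eta,\bar\zeta)} .
\]
The Gram matrix of the \(\eta_a(y)\) for \(\sigma(\tau)\) is
therefore real. It is positive on real vectors, hence positive
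definite. This proves the claim.

Now \(s=\eta_1\wedge\dots\wedge\eta_m\) is a nonzero \(L\)-invariant
holomorphic section of \(\bigwedge^m\cH\), and \(\Pi\) multiplies it
by constants. Lemma~\ref{lem:integral} shows that \(\log|s|^2\) is
pluriharmonic. By Lemma~\ref{lem:flat}, \(s\) takes values in
\(\bigwedge^m\cN\), a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:split}]
Let \(\overline L\) be the closure of \(L\) in \(G\), with Lie algebra
\(\overline\fl\). It acts trivially on \(\fs\). The image of
\(\overline\fl\) in \(\fs\) is thus central, hence zero. So
\(\overline\fl\) is tangent to \(\cN\).

The action of \(\fl\) on the space of parallel vector fields is
complex linear in \(\fl\) and is by skew-Hermitian operators. It is
therefore zero, and \(\overline L\) fixes every parallel field.
Suppose that \(\xi\in\overline\fl\) vanishes at \(x\). Its
linearization kills \(\cN_x\), takes values in \(\cN_x\), and is
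skew-adjoint. Hence \(\xi=0\). It follows that
\(\dim_{\mathbb R}\overline\fl\le2k\), so \(L=\overline L\).

Thus \(L\) acts properly. Its stabilizers are compact and discrete,
hence finite. The quotient \(Y\) is a complex orbifold, and
\(g_\cH(0)\) defines \(g_Y\).
\end{proof}

\subsection{The transverse orbits}
For \(x\in\tM\), extend evaluation to a complex linear map
\(\ev_x\colon\fs_\C\to\cH_x\). Its kernel \(\fq_x\) is a subalgebra.
Put \(\fv_x=\fs\cap\fq_x\).

\begin{lemma}\label{lem:orbits}
For every \(x\), the subalgebra \(\fq_x\) is parabolic, \(\fv_x\) is
a maximal compactly embedded subalgebra of \(\fs\), and
\(\ev_x(\fs)=\ev_x(\fs_\C)\).
\end{lemma}
\begin{proof}
We omit the subscript \(x\). Using the Killing form, regard the
polynomial \(\eta\mapsto\tr(\ad\eta)^m\) as an element of
\(\operatorname{Sym}^m\fs_\C\). It is invariant under all
automorphisms, so its evaluation descends to a holomorphic section of
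\(\operatorname{Sym}^m\cH\) on \(M\). If this section were nonzero,
the logarithm of its norm would be psh on \(M\), hence constant.
Lemma~\ref{lem:flat} excludes this.

Under the Killing form, the pullbacks by \(\ev\) of covectors on
\(\cH_x\) correspond to \(\mathfrak n=\fq^\perp\). We have therefore
shown that \(\tr(\ad\eta)^m=0\) for all \(\eta\in\mathfrak n\) and
\(m\ge1\). So \(\mathfrak n\) consists of nilpotent elements. It is
isotropic by the case \(m=2\), which gives \(\mathfrak n\subset\fq\).
Since \([\fq,\mathfrak n]\subset\mathfrak n\), it is a subalgebra.
By Engel's theorem it lies in the nilradical of some Borel subalgebra
\(\mathfrak b\). Then \(\fq=\mathfrak n^\perp\supset\mathfrak b\), so
\(\fq\) is parabolic.

An element of \(\mathfrak g\) whose value at \(x\) is tangent to
\(\cN\) can be made to vanish there by subtracting an element of
\(\fl\). Thus \(\fv\) is the image of the Lie algebra of the compact
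stabilizer \(G_x\), and it is compactly embedded. Its complexification
\(\fq\cap\bar\fq\) is an intersection of two parabolic subalgebras, so
it has full rank. A maximal abelian subalgebra \(\ft\subset\fv\) is
therefore a Cartan subalgebra of \(\fs\). Conjugation sends each root
\(\alpha\) of \(\ft_\C\) to \(-\alpha\), and at least one of these two
is a root of \(\fq\). For every real subalgebra
\(\fk\supset\ft\), it follows that
\[
 \fk_\C=(\fk_\C\cap\fq)+(\fk_\C\cap\bar\fq),
 \qquad\text{and hence}\qquad \ev(\fk)=\ev(\fk_\C).
\]
Taking \(\fk=\fs\) gives the last assertion.

Now let \(\fk\supset\fv\) be maximal compactly embedded. Its orbit
\(O\) through \(x\) in a local leaf space is a complex submanifold.
Let \(\zeta_a\) be an orthonormal basis for an invariant inner product
on \(\fk\). The function \(\sum|\zeta_a|^2\) is constant on \(O\),
while nonpositive curvature gives
\[
 \partial\bar\partial\sum_a|\zeta_a|^2(u,\bar u)
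 \ge\sum_a|\nabla_u\zeta_a|^2 .
\]
So every element of \(\fk\) is parallel along \(O\). The elements of
\(\ft\) vanish at \(x\), hence on \(O\), and so they act trivially on
\(T_xO=\fk/\fv\). Since \(\ft\) is its own centralizer in \(\fs\),
we conclude that \(\fk=\fv\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fibration}}
\noindent\emph{The holomorphic product.}
Maximal compactly embedded subalgebras are conjugate, so \(\ev_x\)
has constant rank. Hence \(\beta(x)=\fq_x\) defines a holomorphic map
from \(\tM\) to a flag manifold of \(\fs_\C\). It is \(L\)-invariant
and \(G\)-equivariant. By Lemma~\ref{lem:orbits}, each point of its
image has an open \(G^0\)-orbit. The image is connected, so it is a
single open orbit \(\Omega\).

A compact ideal of \(\fs\) lies in every \(\fv_x\), and is therefore
zero. Thus \(\Omega\) is the symmetric space of noncompact type
associated with \(\fs\), with an invariant complex structure. It is a
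bounded symmetric domain.

Fix \(o\in\Omega\), and let \(Y'=\beta^{-1}(o)/L\). The stabilizer of
\(o\) in \(G^0\) is connected, since \(\Omega\) is simply connected.
Its Lie algebra vanishes along \(Y'\), so it fixes \(Y'\) pointwise.
Therefore
\[
 \Omega\times Y'\longrightarrow Y,\qquad (a\cdot o,y)\longmapsto a\cdot y
 \quad(a\in G^0)
\]
is a well-defined diffeomorphism of orbifolds. It is holomorphic in
\(y\). It is holomorphic in the first variable because it inverts
\(\beta\) on each complex orbit. The group \(G\) preserves the two
factors, since it permutes the \(G^0\)-orbits and the fibers of
\(\beta\).

\smallskip
\noindent\emph{The metric product.}
The stabilizer of \(o\) acts trivially on \(TY'\) and has no nonzero
fixed vector in \(T_o\Omega\). By \(G^0\)-invariance,
\[
 g_\cH(t)=\sum_i\lambda_i(y,t)\,g_i+g'(t).
\]
Here the \(g_i\) are the Bergman metrics of the irreducible factors
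\(\Omega_i\), and \(g'(t)\) is a metric on \(Y'\). By
Lemma~\ref{lem:flat}, applied locally to a constant field tangent to
\(\Omega_i\) along \(\{o\}\times Y'\), each
\(\log\lambda_i(\cdot,0)\) is psh. The group \(\Pi\) permutes these
functions, so they descend to a finite cover of \(M\) and are
constant. Thus \(g_Y\) is a product, and \(g'(0)\) has nonpositive
bisectional curvature.

\smallskip
\noindent\emph{The base.}
We have \(G=\Pi G^0\), and the discrete group \(G/G^0\) acts properly
on \(Y'=\tM/G^0\). Hence \(Z=\tM/G\) is a compact complex orbifold,
and \(M\to Z\) is an orbifold submersion. The expression
\[
 \det g'(\tau)\prod_i\lambda_i(\cdot,\tau)^{\dim\Omega_i}
\]
defines a \(\Pi\)-invariant metric on \(K_{Y'}^{-1}\). Its curvature
is \(-\sigma(\tau)|_{Y'}<0\). So \(K_Z\) is positive, and it is ample
by Baily's embedding theorem for orbifolds \cite{Baily}. This proves
(1).

\smallskip
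\noindent\emph{The fibers.}
The fiber through the image of \(x\) is \(\Pi\backslash Gx\). It is
the closure of the leaf through that point, because \(\Pi L\) is dense
in \(G\) and \(Gx\) is closed. It is covered by the homogeneous
manifold \(G^0x\), which fibers over \(\Omega\) with \(L\)-orbits as
fibers. Since \(\Omega\) is contractible, the universal cover of
\(G^0x\) is a holomorphic principal \(\widetilde L\)-bundle over
\(\Omega\). Since \(\Omega\) is also Stein, this bundle is trivial by
Grauert's theorem \cite{Grauert}. This proves (2).

\smallskip
\noindent\emph{The solvable case.}
Auslander's theorem concerns the image of a discrete subgroup in the
quotient of a Lie group by a closed connected solvable normal
subgroup. It states that the closure of this image has solvable
identity component \cite[Theorem 8.24]{Rag}. If \(L\) is solvable, it
follows that \((G/L)^0\) is solvable. Then \(\fs=0\) by
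Lemma~\ref{lem:semisimple}, and \(\Omega\) is a point. The fibers are
the leaves of \(\cN\), which are Chern-flat. If \(n\le3\), then either
\(\dim L\le2\) and \(L\) is solvable, or \(Y\) is a point. This proves
(3).\qed

\section{Further aspects}\label{sec:further}
\subsection{Nonnegative bisectional curvature}
Section~\ref{sec:flow} used \eqref{eq:nonpos} only through the initial
inequality \(|\langle R(u,\bar u)x,x\rangle|\le\sigma(u,\bar u)|x|^2\).
For nonnegative curvature this inequality holds with \(-\sigma\) in
place of \(\sigma\). The change reverses the sign of \(\tr Q\) in
\eqref{eq:evol}, and only its absolute value entered the estimates.
In the last step of Proposition~\ref{prop:killing}, the minimum is
replaced by a maximum. We obtain the group action of \cite{Ust} for
the given metric.

\begin{corollary}\label{cor:positive}
Let \((M,g)\) be a compact Hermitian manifold with nonnegative
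bisectional curvature and Ricci rank \(r\). Then \((\tM,g)\) admits a
locally free, holomorphic, isometric action of a complex Lie group of
dimension \(n-r\). Its orbits are tangent to the kernel of
\(\Ric^{(1)}\).
\end{corollary}

The holonomy splitting fails for this sign. The standard Hopf metric
has a one-dimensional Ricci kernel. In dimension two its Chern
holonomy is the central circle \cite[Appendix A]{Liao}, which fixes no
nonzero vector.

\subsection{The K\"ahler case}
If \(g\) is K\"ahler, then \(D=\nabla\) is torsion-free. The algebra
\(\fl\) consists of parallel fields and is abelian, and \(\cH\) is
integrable. Theorem~\ref{thm:fibration} then gives the fibration by
flat manifolds found in \cite{WZ,Liu}. Those papers also remove the
orbifold points of the base by a finite cover of \(M\). We do not know
whether this is always possible when \(\cH\) is not integrable.

\appendix
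\section{Coordinate calculations}\label{app}
\subsection{The connection \(D\)}
By definition, \(D_k\partial_i=\Gamma_{ik}^p\partial_p\). For
holomorphic \(\xi\), this gives
\[
 D_k\xi^p=\partial_k\xi^p+\Gamma_{ik}^p\xi^i,\qquad
 (\Lie_\xi g)_{k\bar l}=\xi^i\partial_ig_{k\bar l}
   +g_{p\bar l}\partial_k\xi^p=g_{p\bar l}D_k\xi^p .
\]
Together with \(\Gamma_{ik}^k=\partial_i\log\det g\), these prove
\eqref{eq:first}. Applying \(\partial_{\bar j}\) to \(\Gamma_{ik}^p\)
and to \(T_{ik}^p\) gives the first identity in \eqref{eq:curvD} and
equation \eqref{eq:bianchi}. The Chern curvature has no
\((2,0)\)-part, so
\[
 \partial_k\Gamma_{il}^p=\partial_i\Gamma_{kl}^p
 -\Gamma_{km}^p\Gamma_{il}^m+\Gamma_{im}^p\Gamma_{kl}^m .
\]
Substitution yields the second identity in \eqref{eq:curvD}:
\begin{align*}
 (R^D_{kl})_i{}^p
 &=\partial_k\Gamma_{il}^p-\partial_l\Gamma_{ik}^p
   +\Gamma_{mk}^p\Gamma_{il}^m-\Gamma_{ml}^p\Gamma_{ik}^m\\
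 &=\partial_iT_{kl}^p+\Gamma_{im}^pT_{kl}^m
   -\Gamma_{il}^mT_{km}^p-\Gamma_{ik}^mT_{ml}^p
  =\nabla_iT_{kl}^p .
\end{align*}

\subsection{The evolution of curvature}
Let \(\widehat\nabla_i=\partial_i+[\Gamma_i,\cdot\,]\) act on the
endomorphism factor only. The flow gives
\(\partial_t\Gamma_i=-\widehat\nabla_iS\), so
\(\partial_tR_{i\bar j}=\partial_{\bar j}\widehat\nabla_iS\).
The Bianchi identities are
\(\widehat\nabla_iR_{k\bar l}=\widehat\nabla_kR_{i\bar l}\) and
\(\partial_{\bar j}R_{k\bar l}=\partial_{\bar l}R_{k\bar j}\). Hence
\[
 \partial_tR_{i\bar j}
 =(\partial_i\partial_{\bar j}g^{p\bar q})R_{p\bar q}
 +(\partial_ig^{p\bar l})\partial_{\bar l}R_{p\bar j}
 +(\partial_{\bar j}g^{k\bar q})\widehat\nabla_kR_{i\bar q}
 +g^{k\bar l}\partial_{\bar j}\widehat\nabla_kR_{i\bar l}.
\]
Commuting derivatives twice gives
\[
 \partial_{\bar j}\widehat\nabla_kR_{i\bar l}
 =\partial_{\bar l}\widehat\nabla_kR_{i\bar j}
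  +[R_{k\bar l},R_{i\bar j}]+[R_{i\bar l},R_{k\bar j}].
\]
The derivatives of the inverse metric are
\[
 \partial_ig^{p\bar l}=-g^{k\bar l}\Gamma_{ik}^p,\qquad
 \partial_{\bar j}g^{k\bar q}=-g^{k\bar l}\overline{\Gamma_{jl}^q},\qquad
 \partial_i\partial_{\bar j}g^{p\bar q}
 =g^{k\bar l}\Gamma_{ik}^p\overline{\Gamma_{jl}^q}
  +g^{k\bar q}R_{i\bar jk}{}^p .
\]
Finally,
\[
 D_{\bar l}D_kR_{i\bar j}
 =\partial_{\bar l}\widehat\nabla_kR_{i\bar j}
 +R_{i\bar lk}{}^pR_{p\bar j}
 -\Gamma_{ik}^p\partial_{\bar l}R_{p\bar j}
 -\overline{\Gamma_{jl}^q}\,\widehat\nabla_kR_{i\bar q}
 +\Gamma_{ik}^p\overline{\Gamma_{jl}^q}R_{p\bar q}.
\]
Comparing these formulas gives \(\Box R=Q\). Taking the trace gives
\(\Box\sigma=-\tr Q\).

\end{document}
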